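\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\Uh}{\widehat U}
\newcommand{\Ud}{\dot U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\bm}{\mathbf m}
\newcommand{\bt}{\mathbf t}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\pair}[2]{\langle #1,\al_{#2}^\vee\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title{Center of the completed quantum affine algebra $U_q(\gh)$}
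\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the center of the completed quantum affine algebra of every type, twisted or untwisted, at every level. At the critical level it is a completed polynomial algebra in the Reshetikhin--Semenov-Tian-Shansky elements, which gives a quantum version of the Feigin--Frenkel theorem. The center is also a completed polynomial algebra when the canonical central element differs from its critical value by a root of unity, and it is trivial in all other cases. The proof converts central elements into traces and reduces these along the intersections of standard and current Borel subalgebras.
\end{abstract}

\section{Introduction}

The center of a completed affine enveloping algebra consists of scalars unless the level is critical. At the critical level the theorem of Feigin and Frenkel \cite{FF,F} identifies it with a completed polynomial algebra in the Fourier coefficients of the Segal--Sugawara fields. Quantum counterparts of these fields were found by Reshetikhin and Semenov-Tian-Shansky \cite{RS}. Ding and Etingof \cite{DE} attached such a field to every finite-dimensional module and proved that the assignment is multiplicative. They also showed that these central elements produce all singular vectors of a generic Verma module. Frenkel and Reshetikhin \cite{FR1,FR2} related the fields to deformed $W$-algebras and to $q$-characters, and explicit formulas in type $A$ were given in \cite{FJMR,JLM}.

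These works construct central elements. The other half of a quantum Feigin--Frenkel theorem is the statement that there are no others. To our knowledge it has not been proved in any type. It does not follow from the result on Verma modules, since central elements of positive degree act there by zero. The nearest result we know is \cite{JKMY}, where the center of the rational quantum affine vertex algebra of type $A$ is found, for a formal deformation parameter, with the help of the classical theorem.

A quantum affine algebra has standard Borel subalgebras and Borel subalgebras generated by Drinfeld currents. Enriquez, Khoroshkin and Pakuliak \cite{EKP} constructed weight functions by splitting a Borel subalgebra of one kind into its intersections with those of the other kind and projecting onto one factor. Khoroshkin and Shapiro \cite{KS} computed these projections for $A_2^{(2)}$. We apply the same splitting to the center. The pairing of the standard Borel subalgebras turns a central element into a twisted trace on the algebra of level zero; in finite type this step goes back to Drinfeld \cite{D2} and Rosso \cite{R}. At a maximal weight the splitting reduces such a trace to the Cartan currents. There it is controlled by a degenerate form of the relations for Weyl modules found by Chari and Pressley \cite{CP3}; see also \cite{BN}.

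Our main result describes the center for every affine type and every value $C$ of the canonical central element. Let $q^{-g}$ be the critical value and put $\zeta=C^2q^{2g}$. If $\zeta$ is not a root of unity, the center consists of scalars. If $\zeta$ is a root of unity, it is a completed polynomial algebra in the coefficients of explicit series, one for each node of the finite Dynkin diagram. For $\zeta=1$ these are the series of \cite{RS,DE} for the fundamental modules. For $\zeta\ne1$ they appear to be new. The classical theorem is not used in the proof. We do not discuss the Poisson structure of the center.

Section 2 fixes the two presentations of the algebra. Section 3 recalls the intersections of Borel subalgebras and states the correspondence between central elements and traces. The central currents are introduced in Section 4, and the main theorems are stated in Section 5. Section 6 contains the proofs and Section 7 gives examples.

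\section{Two descriptions of the quantum affine algebra}

\subsection{Root data}

Let $\gh$ be an affine Kac--Moody algebra with simple roots $\al_j$, $j\in\hat I=I\sqcup\{0\}$, and null root $\delta=\sum \mathsf a_j\al_j$. We use Kac's choice of the node $0$, except that in type $A_{2n}^{(2)}$ the root $\al_0$ is the long simple root. Thus $\mathsf a_0=1$. The invariant form is normalized so that the numbers $(\al_j,\al_j)/2$ are coprime positive integers.

Put $Q=\sum_{i\in I}\ZZ\al_i$ and $\NN=\{0,1,2,\dots\}$. An element $\beta$ of the affine root lattice is written as $\beta=\bar\beta+(\deg\beta)\delta$ with $\bar\beta\in Q$. We call $\bar\beta$ its \emph{finite part} and set $\epsilon_j=\deg\al_j=\delta_{j0}$. Let $2\rho\in Q$ be the sum of the positive roots of the finite root system with nodes $I$, and put $g=\frac12\sum_j\mathsf a_j(\al_j,\al_j)$. Then
\begin{equation}\label{rho}
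(\al_j,\al_j)=(2\rho,\bar\al_j)+2g\epsilon_j,\qquad j\in\hat I .
\end{equation}
In untwisted types $g$ is the dual Coxeter number times the lacing number.

For $i\in I$ put $m_i=2$ if $\gh$ is of type $A_{2n}^{(2)}$ and $\al_i$ is the short simple root, and $m_i=1$ otherwise. Let $d_i$ be the least positive integer for which $\al_i'=d_i\delta-m_i\al_i$ is a root. The lattice of level zero weights is
$$
X=\{\mu\in\mathbb Q\ot Q:\ \pair\mu j\in\ZZ\ \text{ for all }j\in\hat I\}=\bigoplus_{i\in I}\ZZ\varpi_i,
\qquad \pair{\varpi_i}{k}=m_i\delta_{ik}\quad(i,k\in I).
$$
We write $\mu=\sum\mu_i\varpi_i$. The relation $\mu\ge\nu$ means $\mu-\nu\in\sum_{i\in I}\NN\al_i$.

\subsection{Chevalley generators}

Let $q\in\CC^\times$ not be a root of unity. Fix a logarithm of $q$ and put $q_j=q^{(\al_j,\al_j)/2}$. For $C\in\CC^\times$ the algebra $U=U_C$ has generators $E_j,F_j$ $(j\in\hat I)$ and $k_\nu$ $(\nu\in X)$. The $k_\nu$ span the group algebra $U^0$ of $X$. The remaining relations are the quantum Serre relations and
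$$
k_\nu E_j=q^{(\nu,\al_j)}E_jk_\nu,\qquad k_\nu F_j=q^{-(\nu,\al_j)}F_jk_\nu,\qquad
[E_j,F_k]=\delta_{jk}\frac{K_j-K_j^{-1}}{q_j-q_j^{-1}},
$$
where $K_j=C^{\epsilon_j}k_{\bar\al_j}$. The critical level is $C=q^{-g}$. Throughout,
$$
\zeta=C^2q^{2g}.
$$
The algebra is graded by the affine root lattice, so its homogeneous elements have a degree and a finite weight. Let $U^+$ and $U^-$ be generated by the $E_j$ and by the $F_j$, and let $U^\pm_\beta$ be their components of weight $\pm\beta$. We have $U=U^-\ot U^0\ot U^+$. The standard comultiplication $\Delta\colon U_C\to U_1\ot U_C$ is
$$
\Delta(E_j)=E_j\ot1+K_j\ot E_j,\qquad \Delta(F_j)=F_j\ot K_j^{-1}+1\ot F_j,\qquad \Delta(k_\nu)=k_\nu\ot k_\nu .
$$

Let $\Ud$ be Lusztig's modified form of the level zero algebra $U_1$, with idempotents $1_\mu$ for all $\mu\in\frac12X$. Thus $k_\nu1_\mu=q^{(\nu,\mu)}1_\mu$, and $x1_\mu=1_{\mu+\bar\beta}x$ for $x$ of weight $\beta$. We have
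$$
\Ud=\bigoplus_{\beta,\mu,\gamma}U^+_\beta\,1_\mu\,U^-_\gamma .
$$
Let $\Ud_{\le N}$ be the sum of the terms with $\deg\gamma\le N$, so that $\Ud_{\le-1}=0$. It is the span of the elements $w1_\mu$, where $w$ is a word in the $E_j,F_j$ with at most $N$ letters $F_0$. Hence these subspaces form an algebra filtration.

\subsection{Drinfeld currents}

The same algebra is generated by $U^0$ and the modes of currents $e_i(z)$, $f_i(z)$ and of Cartan currents, $i\in I$; see \cite{D1,B1,Da}. The two current Borel subalgebras contain the modes of all $e_i(z)$ and of all $f_i(z)$ respectively. We need only the consequences of this realization listed in Section \ref{borel}.

Several of the quoted structure theorems are proved over $\mathbb Q(q)$. As is customary \cite{FR2,H}, we use them for any $q$ that is not a root of unity. A reader who wishes to keep to the letter of the references may take $q$ transcendental. Our arguments impose no further condition on $q$.

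\section{Intersections of Borel subalgebras and traces}

\subsection{Borel subalgebras and projections}\label{borel}

Up to factors from $U^0$, the current subalgebras cut $U^\pm$ into three subalgebras $U^\pm_f$, $U^\pm_h$, $U^\pm_e$. They are generated by the root vectors of negative, zero and positive finite weight in the convex basis of \cite{B2,Da,BN}. We use four known facts.

\begin{itemize}
\item[(B1)] \cite{B2,Da,BN}. Multiplication gives $U^\pm=U_f^\pm\ot U_h^\pm\ot U_e^\pm$. The algebra $U_e^\pm$ is spanned by $1$ and by homogeneous elements of finite weight $>0$. The algebra $U^\pm_f$ is spanned by $1$ and by homogeneous elements of finite weight $<0$. The algebra $U_h^\pm$ is a polynomial ring in elements $H^\pm_{i,a}$ $(i\in I,\ a\ge1)$ of weight $\pm ad_i\delta$, the coefficients of the Chari--Pressley series. In $U_1$ all $H^\pm_{i,a}$ commute.
\end{itemize}
We put $H^\pm_{i,0}=1$. Define projections $P^\pm\colon U^\pm\to U^\pm_h$ by $P^\pm(fhe)=\varepsilon(f)\,h\,\varepsilon(e)$, where $\varepsilon$ is the counit. The sign $\doteq$ denotes equality up to a nonzero scalar.
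\begin{itemize}
\item[(B2)] \cite{B1,Da} for the rank one subalgebras, \cite{CP1,CP2,BN} for the projections. For $i\in I$ the root vectors $E_i'\in U^+_{\al_i'}$ and $F_i'\in U^-_{\al_i'}$ satisfy $[E_i,F_i']=[E_i',F_i]=0$ and $[E_i',F_i']\in U^0$. Moreover,
$$
P^+\bigl(E_i^{m_ia}(E_i')^a\bigr)\doteq H^+_{i,a},\qquad P^-\bigl((F_i')^aF_i^{m_ia}\bigr)\doteq H^-_{i,a}.
$$

\item[(B3)] \cite{CP1,CP4,CP2,H}. Simple finite-dimensional $U_1$-modules with weights in $X$ are classified by tuples of polynomials $\pi_i(t)=\prod_p(1+z_{i,p}t)$, $z_{i,p}\in\CC^\times$. The module has a one-dimensional space of weight $\sum(\deg\pi_i)\varpi_i$, and its other weights are smaller. On this space the series $\sum_aH^+_{i,a}t^a$ and $\sum_aH^-_{i,a}t^a$ act by $\pi_i(t)$ and $\prod_p(1+c_iz_{i,p}^{-1}t)$, where $c_i\neq0$ depends only on normalizations. On a tensor product of highest vectors these eigenvalues multiply.

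\item[(B4)] \cite{B1,Da,BN}. Let $T_j$ be the Lusztig automorphisms of $U_1$ used to define the root vectors. Every translation in the affine Weyl group is the image of a product of the $T_j^{\pm1}$ that fixes $U_h^+$ and $U_h^-$ pointwise.
\end{itemize}

\subsection{Completions}

Let $I_N=\sum_{\deg\gamma\ge N}U^-U^0U^+_\gamma$. This is a left ideal, and $I_{N+k}\,w\subset I_N$ if $w$ is a word with at most $k$ letters $F_0$. Therefore
$$
\Uh=\varprojlim U/I_N
$$
is an algebra. It acts on every module in which each vector is killed by some $I_N$, in particular on all highest weight modules. Let $\hat I_N$ be the kernel of $\Uh\to U/I_N$. An element of $\Uh$ is central if and only if it commutes with $U$.

We also use the space $\widetilde U=\prod_{\beta,\nu,\gamma}U^-_\beta k_\nu U^+_\gamma$ of arbitrary formal sums. Multiplication by a generator changes the triple $(\beta,\nu,\gamma)$ in one of finitely many ways. Hence $\widetilde U$ is a $U$-bimodule, and it contains $\Uh$.

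\subsection{The tensor of the pairing}

Define $\bar\Delta$ on generators by the formulas for $\Delta$ with $K_j$ and $K_j^{-1}$ interchanged, and $\bar\Delta(k_\nu)=\Delta(k_\nu)$. The pairing of $U^-$ with $U^+$ is nondegenerate. It provides bases $x_{\beta,p}$ of $U^+_\beta$ and $y_{\beta,p}$ of $U_\beta^-$ such that
\begin{equation}\label{theta}
\Theta=\sum_{\beta,p}y_{\beta,p}\ot x_{\beta,p}=1+\sum_j(q_j-q_j^{-1})F_j\ot E_j+\cdots
\qquad\text{satisfies}\qquad \Theta\Delta(x)=\bar\Delta(x)\Theta
\end{equation}
for each generator $x$. This is the inverse of the quasi-$R$-matrix of \cite[Chapter 4]{L}.

From now on the first tensor factor lies in $\Ud$ and the second in $U$, to which we temporarily adjoin $k_\mu$ for $\mu\in\frac12X$. Let $\tau$ multiply a tensor by $C^{-n}$ when its first factor has degree $n$. Put
$$
\Pi=\sum_\mu1_\mu\ot k_\mu,\qquad R^+=\Pi\,\Theta,\qquad R^-=\tau(\Pi\,\Theta^{21}),\qquad \Gamma=R^-R^+ .
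$$
The comultiplication formulas for $\Theta$ \cite[4.2]{L} take the usual form
\begin{equation}\label{hex}
(\Delta\ot1)R^+=R^+_{13}R^+_{23},\qquad (\Delta\ot1)R^-=R^-_{23}R^-_{13},
\end{equation}
where the first two factors have level zero.

For a linear functional $\ph$ on $\Ud$ put $Z(\ph)=(\ph\ot1)\bigl((k_{2\rho}\ot1)\Gamma\bigr)$. Explicitly,
\begin{equation}\label{Z}
Z(\ph)=\sum C^{-\deg\beta}q^{(2\rho-\bar\beta,\,\mu+\bar\beta)}\;
\ph(x_{\beta,p}1_\mu y_{\gamma,p'})\;\,y_{\beta,p}\,k_{2\mu+\bar\beta}\,x_{\gamma,p'} .
\end{equation}
For fixed $\beta$ the map $\mu\mapsto2\mu+\bar\beta$ is a bijection $\frac12X\to X$. So $Z$ is a linear bijection from $\Ud^*$ onto $\widetilde U$.

\subsection{Central elements as traces}

We call $\ph\in\Ud^*$ a \emph{$\zeta$-trace} if
$$
\ph(ab)=\zeta^{\deg a}\ph(ba)\qquad\text{for all homogeneous }a,b\in\Ud .
$$
A $\zeta$-trace vanishes on $1_\mu\Ud1_\nu$ for $\mu\ne\nu$. We call $\ph$ \emph{locally finite} if for each $N$ there are only finitely many triples $(\beta,\mu,\gamma)$ with $\deg\gamma\le N$ and $\ph(U^+_\beta1_\mu U^-_\gamma)\ne0$.

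\begin{prop}\label{traces}
The map $Z$ is a bijection from the space of locally finite $\zeta$-traces onto the center of $\Uh$. Moreover, $Z(\ph)\in\hat I_{N+1}$ if and only if $\ph$ vanishes on $\Ud_{\le N}$.
\end{prop}

The proof is given in Section \ref{pf-traces}.

\section{Central currents}

\subsection{Definitions}

Let $V$ be a finite-dimensional $U_1$-module with weights in $X$. Suppose it carries an operator $\sigma$ with $\sigma a=\zeta^{\deg a}a\sigma$ for all homogeneous $a\in U_1$. Let $V(u)$ be the same space on which $a$ acts as $u^{\deg a}a$.

The coefficient of $u^{-n}$ in $\Tr_{V(u)}(\sigma a)$ is a $\zeta$-trace in $a$. It is locally finite, because it vanishes on $U^+_\beta1_\mu U^-_\gamma$ unless $\deg\gamma-\deg\beta=n$ and $\mu$, $\mu+\bar\beta$, $\mu+\bar\gamma$ are weights of $V$. By Proposition \ref{traces} it defines a central element $\ell_{V,n}\in\Uh$. If $L_V^\pm(u)$ denotes the image of $R^\pm$ on $V(u)$, then
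\begin{equation}\label{current}
\ell_V(u)=\sum_{n\in\ZZ}\ell_{V,n}u^{-n}=\Tr_V\bigl(\sigma k_{2\rho}L^-_V(u)L_V^+(u)\bigr).
\end{equation}
We call $\ell_V(u)$ a \emph{central current}. For $\zeta=1$ and $\sigma=1$ this is the series of \cite{RS,DE}, written in our conventions.

\subsection{Multiplicative property}

For $\zeta=1$ the following statement is the multiplicativity of \cite{DE}. The proof in general is the standard one.

\begin{prop}\label{mult}
Let $(W_1,\sigma_1),\dots,(W_l,\sigma_l)$ be modules as above. Then $\ell_{W_1,n_1}\cdots\ell_{W_l,n_l}=Z(\ph)$, where $\ph(a)$ is the coefficient of $u_1^{-n_1}\cdots u_l^{-n_l}$ in the trace of $(\sigma_1\ot\dots\ot\sigma_l)\,a$ on $W_1(u_1)\ot\dots\ot W_l(u_l)$.
\end{prop}

\section{Calculation of the center}

\subsection{Required notation}

Suppose that $\zeta$ is a root of unity, and let $r_i$ be the order of $\zeta^{d_i}$. Let $V_i$ be the simple module with
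$$
\pi_i(t)=1+t^{r_i},\qquad \pi_k(t)=1\quad(k\ne i).
$$
Its highest weight is $r_i\varpi_i$. These polynomials do not change under $\pi_k(t)\mapsto\pi_k(\zeta^{d_k}t)$, so $V_i(\zeta)\cong V_i$ by (B3). Hence $V_i$ carries a unique operator $\sigma$ as in Section 4 that fixes the highest vector. Put
$$
\ell_{i,n}=\ell_{V_i,\,r_id_in},\qquad i\in I,\quad n\in\ZZ .
$$
A formal monomial in these symbols is written as
\begin{equation}\label{mon}
\bm=\prod_{i\in I}\prod_{p=1}^{l_i}\ell_{i,n_{i,p}},\qquad n_{i,1}\ge\dots\ge n_{i,l_i}.
\end{equation}
Its \emph{weight}, \emph{degree} and \emph{depth} are respectively
$$
\wt\bm=\sum_il_ir_i\varpi_i,\qquad \sum_{i,p}r_id_in_{i,p},\qquad \sum_{i,p}r_id_i\max(n_{i,p},0).
$$
A series $\sum c_\bm\bm$ is \emph{admissible} if it contains only finitely many monomials of each depth.

\subsection{Main results}

\begin{theor}\label{T1}
If $\zeta=C^2q^{2g}$ is not a root of unity, the center of $\Uh$ is $\CC$.
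\end{theor}

\begin{theor}\label{T2}
Let $\zeta$ be a root of unity. Every admissible series converges in $\Uh$ to a central element, and every central element is the sum of a unique admissible series. The sum lies in $\hat I_N$ if and only if all its monomials have depth at least $N$. Thus the center of $\Uh$ is isomorphic, as a topological algebra, to
$$
\varprojlim_N\ \CC[\ell_{i,n}:\ i\in I,\ n\in\ZZ]\,\big/\,(\text{monomials of depth}\ge N).
$$
\end{theor}

For $\zeta=1$ we have $r_i=1$ and $\sigma=1$, and the $V_i$ are the fundamental modules.

\begin{cor}[Quantum Feigin--Frenkel theorem]
At the critical level the coefficients $\ell_{i,n}$ of the Reshetikhin--Semenov-Tian-Shansky series of the fundamental modules are algebraically independent, and they generate the center of $\Uh$ topologically.
\end{cor}

\begin{rem}
The theorems also apply to two common variants of the algebra.

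(i) One may complete $U$ using smaller left ideals $J_N$, generated by homogeneous elements of $U^0U^+$ of degree at least $N$, such as the higher modes of one $L$-operator. Then $U/J_N$ is the tensor product of $U^-$ with a graded quotient of $U^0U^+$, so $\bigcap_M(J_N+I_M)=J_N$. Such a completion therefore embeds in $\Uh$, and each of its central elements is the sum of an admissible series.

(ii) By \eqref{Z} and Proposition \ref{mult}, a monomial $\bm$ involves only those $k_\nu$ with $\nu\in2\wt\bm+Q$. For the completed subalgebra generated by $E_j,F_j,K_j^{\pm1}$, the center therefore consists of the admissible series whose monomials satisfy $2\wt\bm\in Q$.
\end{rem}

\section{Proofs}

\subsection{Proof of Proposition \ref{traces}}\label{pf-traces}

Formula \eqref{Z} shows that $Z(\ph)\in\Uh$ exactly when $\ph$ is locally finite. It also gives the assertion about $\hat I_{N+1}$. It remains to prove that $z=Z(\ph)\in\widetilde U$ commutes with $U$ if and only if $\ph$ is a $\zeta$-trace.

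By the definition of $\Pi$,
$$
\Pi(E_j\ot1)=(E_j\ot k_{\bar\al_j})\Pi,\qquad \Pi(1\ot E_j)=(K_j\ot E_j)\Pi .
$$
The same formulas hold for $F_j$ with the Cartan elements inverted. In the second factor $k_{\bar\al_j}=C^{-\epsilon_j}K_j$. Hence, for each generator $x$,
$$
\Pi\,\bar\Delta(x)=\tau\bigl(\Delta^{op}(x)\bigr)\Pi,\qquad \Pi\,\bar\Delta^{op}(x)=\tau\bigl(\Delta(x)\bigr)\Pi .
$$
Combining this with \eqref{theta} and its flip, we get $R^+\Delta(x)=\tau(\Delta^{op}(x))R^+$ and $R^-\tau(\Delta^{op}(x))=\tau^2(\Delta(x))R^-$. Therefore
\begin{equation}\label{gamma}
\Gamma\,\Delta(x)=\tau^2\bigl(\Delta(x)\bigr)\,\Gamma .
\end{equation}
These manipulations are legitimate. Inserting a generator to the left of $R^-$, between $R^-$ and $R^+$, or to the right of $R^+$ changes the triple $(\beta,\nu,\gamma)$ of the second factor in finitely many ways. So each component of the second factor receives finitely many terms.

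By \eqref{Z}, $z$ commutes with $U^0$ if and only if $\ph$ vanishes on $1_\mu\Ud1_\nu$ for $\mu\ne\nu$. Assume this from now on. Put $\phi(a)=\ph(k_{2\rho}a)$, and write $Z_0(\psi)=(\psi\ot1)\Gamma$. Then $Z_0$ is injective and $z=Z_0(\phi)$.

Take $x=E_j$ in \eqref{gamma} and apply the functional $a\mapsto\phi(K_j^{-1}a)$ to the first factor. We obtain
$$
E_jz-zE_j=Z_0(\psi),\qquad \psi(a)=\phi(K_j^{-1}aE_j)-C^{-2\epsilon_j}q_j^{-2}\phi(E_jK_j^{-1}a).
$$
Now take $x=F_j$ and apply $\phi$. The element $Z_0(a\mapsto\phi(F_ja))$ has finite weight $-\bar\al_j$, so moving $K_j^{-1}$ past it produces $q_j^2$. We obtain
$$
F_jz-zF_j=Z_0(\psi')K_j^{-1},\qquad \psi'(a)=\phi(aF_j)-C^{2\epsilon_j}q_j^2\phi(F_ja).
$$
By \eqref{rho}, the conditions $\psi=0$ and $\psi'=0$ are equivalent to
$$
\ph(E_ja)=\zeta^{\epsilon_j}\ph(aE_j),\qquad \ph(F_ja)=\zeta^{-\epsilon_j}\ph(aF_j)\qquad(a\in\Ud).
$$
Taken for all $j$, they say that $\ph$ is a $\zeta$-trace. \hfill$\square$

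\subsection{Proof of Proposition \ref{mult}}

Write $L_p^\pm=L^\pm_{W_p}(u_p)$. By \eqref{hex}, the image of $\Gamma$ on the tensor product is
$$
L_l^-\cdots L_1^-\,L_1^+\cdots L_l^+ .
$$
The coefficient of $u_p^{-n}$ in $L_p^+$ has entries of degree $n$ in $U^0U^+$, and $L_p^-$ is a power series in $u_p$. So modulo $I_N$ each coefficient of this product is a finite sum.

Multiply by $\sigma_pk_{2\rho}$ in each factor and take the trace over $W_1$. This replaces $L_1^-L_1^+$ by $\ell_{W_1}(u_1)$, whose coefficients are central and can be taken out. Repeating for $W_2,\dots,W_l$ gives $\ell_{W_1}(u_1)\cdots\ell_{W_l}(u_l)$. \hfill$\square$

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

We prove the two theorems together. If $\zeta$ is not a root of unity, we agree that the only monomial is $\bm=1$. It has weight $0$ and depth $0$, and it corresponds to the trace on the trivial module.

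Let $\cM(\la,N)$ be the set of monomials of weight $\la$ and depth $N$. Let $\ph_\bm$ be the trace that corresponds to $\bm$ by Proposition \ref{mult}. For $\bm\in\cM(\la,N)$ we have
\begin{equation}\label{support}
\ph_\bm(\Ud_{\le N-1})=0,\qquad \ph_\bm(1_\mu\Ud1_\mu)=0\quad\text{unless }\mu\le\la .
\end{equation}
The second property holds because all weights of the tensor product are $\le\la$. For the first, note that in the action on the tensor product each letter $F_0$ contributes one factor $u_p^{-1}$, and no other letter contributes a negative power. In particular $\bm\in\hat I_N$, and admissible series converge to central elements.

To the monomial \eqref{mon} we attach the element
$$
H_\bm=\prod_{i\in I}\prod_{c\ge1}H^+_{i,\,r_ia(i,c)}H^-_{i,\,r_ib(i,c)},
$$
where $a(i,c)=\#\{p:n_{i,p}\le-c\}$ and $b(i,c)=\#\{p:n_{i,p}\ge c\}$. Its degree is opposite to that of $\bm$. Passing to conjugate partitions gives the following description. For $\la=\sum l_ir_i\varpi_i$, the elements $H_\bm$ with $\bm\in\cM(\la,N)$ are exactly the monomials in the $H^\pm_{i,r_ia}$ such that
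\begin{itemize}
\item the factor in $U_h^-$ has degree $-N$;
\item no product $H^+_{i,r_ia}H^-_{i,r_ib}$ with $a,b\ge0$ and $a+b>l_i$ divides the monomial.
\end{itemize}
We use two lemmas.

\begin{lem}\label{matrix}
The matrix $\ph_\bm(H_{\bm'}1_\la)$, with $\bm,\bm'\in\cM(\la,N)$, is block diagonal with respect to the degree. Its blocks are finite and invertible.
\end{lem}

For a locally finite $\zeta$-trace $\ph$ put
$$
S_N(\ph)=\{\mu\in\tfrac12X:\ \ph(1_\mu\Ud_{\le N}1_\mu)\ne0\}.
$$
This set is finite. It is empty exactly when $\ph$ vanishes on $\Ud_{\le N}$.

\begin{lem}\label{key}
Let $\ph$ be a locally finite $\zeta$-trace that vanishes on $\Ud_{\le N-1}$, and let $\la$ be a maximal element of $S_N(\ph)$. Then $\ph(H_\bm1_\la)\ne0$ for some $\bm\in\cM(\la,N)$. In particular $\la\in\sum\NN\varpi_i$.
\end{lem}

\emph{Existence of the expansion.} Let $\ph$ be a locally finite $\zeta$-trace that vanishes on $\Ud_{\le N-1}$. We claim that $\ph$ agrees on $\Ud_{\le N}$ with a finite combination of the $\ph_\bm$ of depth $N$. We use induction on the size of the finite set
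$$
D(\ph)=\Bigl\{\nu\in\sum\NN\varpi_i:\ \nu\le\mu\text{ for some }\mu\in S_N(\ph)\Bigr\}.
$$
If $S_N(\ph)$ is empty, there is nothing to prove. Otherwise let $\la$ be a maximal element of it. By Lemma \ref{key}, $\la\in D(\ph)$.

By local finiteness, $\ph(H_\bm1_\la)\ne0$ for only finitely many $\bm\in\cM(\la,N)$. Lemma \ref{matrix} therefore gives a finite combination
$$
\ph'=\ph-\sum_{\bm\in\cM(\la,N)}c_\bm\ph_\bm
$$
that vanishes on all these $H_\bm1_\la$. By \eqref{support}, $\ph'$ vanishes on $\Ud_{\le N-1}$, and $S_N(\ph')\subset S_N(\ph)\cup\{\mu:\mu\le\la\}$. If $\la$ belonged to $S_N(\ph')$, it would be maximal there, contrary to Lemma \ref{key}. Hence $D(\ph')\subset D(\ph)\setminus\{\la\}$, and the claim follows.

Now let $z$ be central, and let $\ph$ be its trace from Proposition \ref{traces}. Applying the claim for $N=0,1,2,\dots$ in turn produces an admissible series with sum $z$.

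\emph{Uniqueness.} Consider a nonzero admissible series $\sum c_\bm\bm$. Let $N$ be the least depth that occurs in it. Let $\la$ be maximal among the weights of its monomials of depth $N$. By \eqref{support}, only monomials from $\cM(\la,N)$ contribute to the values of $\sum c_\bm\ph_\bm$ on the elements $H_{\bm'}1_\la$, $\bm'\in\cM(\la,N)$. By Lemma \ref{matrix}, one of these values is nonzero. So the sum of the series lies in $\hat I_N$ but not in $\hat I_{N+1}$. This proves uniqueness and the assertion about the topology. \hfill$\square$

\subsection{Proof of Lemma \ref{matrix}}

There are finitely many monomials of given weight, depth and degree. The entry $\ph_\bm(H_{\bm'}1_\la)$ vanishes unless $\bm$ and $\bm'$ have the same degree.

The weight $\la$ fixes the numbers $l_i$. The space of weight $\la$ in $\bigotimes_{i,p}V_i(u_{i,p})$ is one-dimensional, and the product of the operators $\sigma$ acts on it by $1$. Put $w_{i,p}=u_{i,p}^{-r_id_i}$. By (B3), on this space
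$$
H^-_{i,r_ib}\doteq\mathsf e_b(w_{i,1},\dots,w_{i,l_i}),\qquad H^+_{i,r_ia}\doteq\mathsf e_a(w_{i,1}^{-1},\dots,w_{i,l_i}^{-1}),
$$
where $\mathsf e_a$ is the elementary symmetric polynomial. The entry $\ph_\bm(H_{\bm'}1_\la)$ is the coefficient of $\prod w_{i,p}^{n_{i,p}}$ in the eigenvalue of $H_{\bm'}$.

In the lexicographic order the leading monomials of the two polynomials above are $w_{i,1}\cdots w_{i,b}$ and $w_{i,l_i-a+1}^{-1}\cdots w_{i,l_i}^{-1}$. So the leading monomial of the eigenvalue of $H_{\bm'}$ is $\prod w_{i,p}^{n'_{i,p}}$, where $n'_{i,p}$ are the indices of $\bm'$. Each block is therefore triangular with nonzero diagonal entries. \hfill$\square$

\subsection{Proof of Lemma \ref{key}}

Let $\cG=\bigoplus_k\cG_k$, $\cG_k=\Ud_{\le k}/\Ud_{\le k-1}$, be the associated graded algebra. Elements of $U^+$ act on it with $\cG$-degree $0$, and elements of $U^-_\gamma$ with $\cG$-degree $\deg\gamma$. The functional $\ph$ induces a functional $\bar\ph$ on $\cG_N$, which we extend by zero to the other components. It is a $\zeta$-trace on $\cG$.

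For $\mu\notin S_N(\ph)$ and homogeneous $a,b\in\cG$ we have $\bar\ph(a1_\mu b)\doteq\bar\ph(1_\mu ba1_\mu)=0$. So $\bar\ph$ descends to the graded algebra
$$
\cA=\cG\big/\bigl(1_\mu:\ \mu\notin S_N(\ph)\bigr).
$$
In $\cA$ the idempotent $1_\la$ is nonzero, only finitely many $1_\mu$ are nonzero, and $1_\mu=0$ for $\mu>\la$. Call a monomial in the $H^\pm_{i,a}$ an \emph{$N$-monomial} if its factor in $U^-_h$ has degree $-N$. We need three statements.

\begin{prop}\label{reduce}
The space $1_\la\cA_N1_\la$ is spanned by the elements $H1_\la$, where $H$ is an $N$-monomial.
\end{prop}

\begin{prop}\label{vanish}
For $i\in I$ we have $\pair\la i\in\NN$. In $\cA$,
$$
H^-_{i,b}H^+_{i,a}1_\la=0\qquad\text{if }a,b\ge0\text{ and }m_i(a+b)>\pair\la i .
$$
\end{prop}

\begin{prop}\label{divide}
Let $\psi$ be any locally finite $\zeta$-trace. If $\psi(H1_\mu)\ne0$ for some $H\in U_h^+U_h^-$, then $\mu\in X$ and $\zeta^{d_i\mu_i}=1$ for all $i\in I$.
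\end{prop}

By Proposition \ref{reduce}, $\ph(H1_\la)\ne0$ for some $N$-monomial $H$. Suppose $H=H^\pm_{i,a}H'$. The trace property and the commutativity in (B1) give $\ph(H1_\la)=\zeta^{\pm ad_i}\ph(H1_\la)$. So $\zeta^{ad_i}=1$ for every factor $H^\pm_{i,a}$ of $H$.

If $\zeta$ is not a root of unity, this forces $H=1$ and $N=0$. Proposition \ref{divide} then gives $\la=0$, as required.

If $\zeta$ is a root of unity, $H$ is a monomial in the $H^\pm_{i,r_ia}$. Propositions \ref{vanish} and \ref{divide} give $\la=\sum l_ir_i\varpi_i$ with $l_i\in\NN$. By Proposition \ref{vanish}, $H$ is not divisible by $H^+_{i,r_ia}H^-_{i,r_ib}$ with $a+b>l_i$. Hence $H=H_\bm$ for some $\bm\in\cM(\la,N)$. \hfill$\square$

\subsection{Proof of Proposition \ref{reduce}}

The space is spanned by the elements $1_\la xy1_\la$ with $x\in U^+$, $y\in U^-_\gamma$ and $\deg\gamma=N$. We use induction on the height of $\gamma$. By (B1) we may take
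$$
x=f^+h^+e^+,\qquad y=f^-h^-e^-,
$$
with homogeneous factors in $U^\pm_f$, $U_h^\pm$, $U_e^\pm$. If $f^+$ is not a scalar, then $1_\la f^+=f^+1_\mu$ with $\mu>\la$, which is zero in $\cA$. In the same way $e^-1_\la=0$ unless $e^-$ is a scalar.

This leaves the products $1_\la h^+e^+f^-h^-1_\la$. The finite weights of $e^+$ and $f^-$ must be opposite. If both are scalars, we are done. Otherwise $e^+1_\la=0$. With $y=f^-h^-$, the commutation relations give
$$
e^+y1_\la=ye^+1_\la+\sum x'y'1_\la=\sum x'y'1_\la ,
$$
where $x'\in U^+$, $y'\in U^-_{\gamma'}$, and $\gamma'$ has smaller height than $\gamma$. Terms with $\deg\gamma'<N$ do not contribute to $\cA_N$. To the remaining terms $1_\la(h^+x')y'1_\la$ we apply the induction hypothesis. \hfill$\square$

\subsection{Proof of Proposition \ref{vanish}}

We drop the index $i$ from $E,F,E',F',m,\al$ and put $n=\pair\la i$. Consider the vector $v=1_\la$ in the module $\cA1_\la$. This module has finitely many weights, and none of them exceeds $\la$. So $Ev=0$ and $F$ is nilpotent. The representation theory of $U_{q_i}(\mathfrak{sl}_2)$ gives $n\in\NN$ and $F^{n+1}v=0$.

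The element $F'$ has $\cG$-degree $d_i>0$, and $[E',F']\in U^0$. Therefore (B2) gives, in $\cG$,
\begin{equation}\label{comm}
[E,F']=[E',F]=[E',F']=0 .
\end{equation}
Put $A=ma$ and $B=mb$, and write $E^{(k)},F^{(k)}$ for divided powers. For an element $x\in U^\pm$ of finite weight zero, $x-P^\pm(x)$ is a sum of products $fhe$ with nonscalar homogeneous $e$. These products kill all vectors of weight $\la$. So by (B2)
\begin{equation}\label{HH}
H^-_{i,b}H^+_{i,a}v\doteq(F')^bF^{(B)}E^{(A)}w,\qquad w=(E')^av .
\end{equation}
The vector $w$ has weight $\la-A\al$.

Assume $A+B>n$. Then $F^{(A+B)}w=(E')^aF^{(A+B)}v=0$ by \eqref{comm}. Apply $(F')^bE^{(2A)}$ to this equality and use the commutation formula for divided powers \cite[23.1.3]{L}. This gives
\begin{equation}\label{sum}
0=\sum_{t=0}^{\min(2A,\,A+B)}\begin{bmatrix}n-A-B\\ t\end{bmatrix}_{q_i}(F')^bF^{(A+B-t)}E^{(2A-t)}w .
\end{equation}

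If $t<A$, the vector $E^{(2A-t)}w$ has weight greater than $\la$, so it vanishes.

If $t=A+k$ with $k>0$, move $F^{(B-k)}$ to the right of $E^{(A-k)}$. By \eqref{comm} the term becomes a combination of the vectors
$$
E^{(A-k-p)}(E')^a\,(F')^bF^{(B-k-p)}v,\qquad p\ge0 .
$$
They vanish because $(F')^bF^{(B-k-p)}v$ has weight $\la+(k+p)\al$.

Only the term $t=A$ of \eqref{sum} remains. Its binomial coefficient is nonzero, since $n-A-B$ is a negative integer and $q$ is not a root of unity. So the right-hand side of \eqref{HH} is zero. \hfill$\square$

\subsection{Proof of Proposition \ref{divide}}

We show that $\psi$ is invariant under the braid group up to powers of $\zeta$. Local finiteness implies that for each $x\in U_1$ we have $\psi(x1_\mu)=0$ for all but finitely many $\mu$.

Fix $j\in\hat I$, and call a letter $E_k$ or $F_k$ \emph{foreign} if $k\ne j$. Let $M_\kappa\subset\Ud$ be the span of the elements $w1_\mu$, where $w$ is a word with at most $\kappa$ foreign letters. Then $M_0$ is a subalgebra and $M_\kappa$ is an $M_0$-bimodule.

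\smallskip
\emph{Step 1. For each $\kappa$ there is $R$ such that $\psi(M_\kappa1_\mu)=0$ whenever $|\pair\mu j|>R$.}

Take a word with at most $\kappa$ foreign letters and move all letters $F_k$, including $F_j$, to the left of all letters $E_k$. By the Serre relations, whenever more than four letters $E_j$ directly precede a foreign $E_k$, some of them can be moved to its right. In the same way letters $F_j$ can be moved to the left. So there is a finite set $\Omega$ of words such that each $w1_\mu\in M_\kappa$ is a combination of elements
$$
F_j^a\,w'\,E_j^b\,1_\mu,\qquad w'\in\Omega ,
$$
which are no longer than $w$ and have no more foreign letters. Choose $R$ so that $\psi(w'1_\mu)=0$ for $w'\in\Omega$ and $\pair\mu j>R$.

Fix $L$. Consider those $\mu$ for which $\psi(w1_\mu)\ne0$ for some word $w$ of length at most $L$ with at most $\kappa$ foreign letters. There are finitely many of them. If there are any, choose one with $\pair\mu j$ maximal. We may take $w=F_j^aw'E_j^b$ with $w'\in\Omega$. The trace property gives
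$$
\psi(yE_j1_\mu)\doteq\psi(E_jy1_{\mu+\bar\al_j}),\qquad \psi(F_jy1_\mu)\doteq\psi(yF_j1_{\mu+\bar\al_j}).
$$
So maximality forces $a=b=0$, and hence $\pair\mu j\le R$. This bound does not depend on $L$. Interchanging the roles of $E$ and $F$ gives the lower bound.

\smallskip
\emph{Step 2. Let $x\in U_1$ have finite weight zero, and put $n=\pair\mu j$. If $n\notin\ZZ$, then $\psi(x1_\mu)=0$. If $n\in\ZZ$, then}
\begin{equation}\label{reflect}
\psi\bigl(T_j(x)1_{\mu'}\bigr)=\zeta^{-n\epsilon_j}\,\psi(x1_\mu),\qquad \mu'=\mu-n\bar\al_j .
\end{equation}

Choose $\kappa$ so that $x1_\mu$ and $T_j(x)1_{\mu'}$ lie in $M_\kappa$, and take $R$ from Step 1. Let $J$ be the ideal of $M_0$ generated by the $1_\nu$ with $|\pair\nu j|>R$. By Step 1 and the trace property, $\psi(M_\kappa J)=0$.

The elements $E_j$ and $F_j$ act nilpotently on $M_0/J$, so all its weights are integral at the node $j$. If $n\notin\ZZ$, it follows that $1_\mu\in J$, and hence $\psi(x1_\mu)=0$.

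Let $n\in\ZZ$. We first check that
\begin{equation}\label{flat}
\Ud J\cap M_\kappa=M_\kappa J .
\end{equation}
By \cite[38.1]{L}, $U^-$ and $U^+$ are free right modules over $\CC[F_j]$ and $\CC[E_j]$. Choose homogeneous bases $\{y\}$ and $\{y'\}$ of these modules. The element $yy'F_j^aE_j^b1_\nu$ differs from the basis element $yF_j^ay'E_j^b1_\nu$ by shorter words with no more foreign letters. Hence $\Ud=\bigoplus yy'M_0$, and $M_\kappa$ is the sum of the summands with at most $\kappa$ foreign letters. So $M_\kappa$ is a direct summand of $\Ud$ as a right $M_0$-module, which implies \eqref{flat}.

Now we use Lusztig's symmetries \cite[5.2, 37.1, 37.2]{L}. On a module where $E_j$ and $F_j$ are locally nilpotent there is an invertible operator $\mathsf T$ with $\mathsf T(xv)=T_j(x)\mathsf T(v)$. The proof in \cite{L} uses integrability only at the node $j$. On vectors of weight $\mu$ the operator $\mathsf T$ is given by a universal series in $E_j,F_j$ whose terms have weight $-n\al_j$. Its inverse is given by a series of the same kind.

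By the Serre relations, $E_j$ and $F_j$ are locally nilpotent on $\Ud1_\mu/\Ud J1_\mu$. Apply the above to this module and to $M_0/J$, and truncate the two series far enough. We obtain homogeneous elements $\bt\in1_{\mu'}M_01_\mu$ and $\bt'\in1_\mu M_01_{\mu'}$, with $\deg\bt=-n\epsilon_j$, such that
$$
\bt'\bt-1_\mu\in J,\qquad \bt\bt'-1_{\mu'}\in J,\qquad T_j(x)\bt-\bt x\in\Ud J .
$$
By \eqref{flat} the last element lies in $M_\kappa J$. Therefore
$$
\psi\bigl(T_j(x)1_{\mu'}\bigr)=\psi\bigl(T_j(x)\bt\bt'\bigr)=\psi(\bt x\bt')=\zeta^{-n\epsilon_j}\psi(x\bt'\bt)=\zeta^{-n\epsilon_j}\psi(x1_\mu).
$$

\smallskip
\emph{Step 3.} Suppose $\psi(H1_\mu)\ne0$. Step 2, applied for all $j$, gives $\mu\in X$.

The simple reflection $s_j$ sends $\mu$ to $\mu-n\al_j=\mu'-n\epsilon_j\delta$. So the exponent in \eqref{reflect} is the coefficient of $\delta$ in $s_j\mu$. Applying \eqref{reflect} to $T_j^{-1}(x)$ and $\mu'$ gives the same formula for $T_j^{-1}$. Now let $T$ be a product of the $T_j^{\pm1}$ with image $w$ in the affine Weyl group, and write $w\mu=\mu''+e\delta$ with $\mu''\in X$. By iteration,
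$$
\psi\bigl(T(H)1_{\mu''}\bigr)=\zeta^{e}\,\psi(H1_\mu).
$$
Take for $w$ the translation $s_{\al_i'}s_{\al_i}$. It sends $\mu$ to $\mu-d_i\mu_i\delta$. By (B4) we can choose $T$ with $T(H)=H$. Hence $\zeta^{d_i\mu_i}=1$. \hfill$\square$

\begin{rem}
For $\zeta=1$ and $\gh$ not of type $A_{2n}^{(2)}$, the proof of Lemma \ref{key} does not need Proposition \ref{divide}. In that case Proposition \ref{vanish} already gives $\la\in\sum\NN\varpi_i$.
\end{rem}

\section{Examples}

By \eqref{Z}, the component of $\ell_{V,0}$ in $U^0$ is
$$
\sum_\mu\Tr(\sigma|V_\mu)\,q^{(2\rho,\mu)}k_{2\mu}.
$$
This component gives the eigenvalue of $\ell_{V,0}$ on Verma modules. In the rank one examples we write $K=K_1$.

For $\gh=\widehat{\mathfrak{sl}}_2$ we have $g=2$ and $\zeta=C^2q^4$. At the critical level $C=q^{-2}$ the module $V_1$ is two-dimensional, and
$$
\ell_{1,0}=qK+q^{-1}K^{-1}+(q-q^{-1})^2(F_1E_1+F_0E_0)+\cdots ,
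$$
where the omitted terms have a factor of height at least $2$ in $U^+$. Since $qK_0=q^{-1}K^{-1}$, this expression contains the Casimir elements of both nodes. The coefficients of the single series $\ell_{V_1}(u)$ generate the whole center topologically.

Now let $\zeta$ have order $r>1$. The module $V_1$ has highest weight $r\varpi_1$, and $\sigma$ commutes with $E_1$ and $F_1$. By Proposition \ref{divide}, the component of $\ell_{1,0}$ in $U^0$ is
$$
(qK)^r+(qK)^{-r}+\mathrm{const}.
$$
The center has one generator in each degree divisible by $r$. For $r=2$ this occurs at $C^2=-q^{-4}$.

For $\gh$ of type $A_2^{(2)}$ we have $\delta=\al_0+2\al_1$, $X=Q$, $\varpi_1=\al_1$ and $g=6$. The deformation parameter of \cite{KS} is $q^2$ in our normalization. At the critical level $C=q^{-6}$ the module $V_1$ is three-dimensional, and the component of $\ell_{1,0}$ in $U^0$ is
$$
q^2K^2+1+q^{-2}K^{-2}.
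$$
The Casimir element of the node $1$ has component $qK+q^{-1}K^{-1}$. It is not congruent modulo $\hat I_1$ to any central element, because its trace is supported on the weights $\pm\al_1/2\notin X$.

Finally, for $\gh$ of type $D_4^{(3)}$ we have $d_i=1$ at the short node and $d_i=3$ at the long node. Let $\zeta$ be a primitive cube root of unity. Then $r_i=3$ at the short node and $r_i=1$ at the long node. The center has two generators in each degree divisible by $3$, and one of the two central currents comes from a fundamental module.

\begin{thebibliography}{FJMR}
\bibitem[B1]{B1} J. Beck, Braid group action and quantum affine algebras, Comm. Math. Phys. 165 (1994), 555--568.
\bibitem[B2]{B2} J. Beck, Convex bases of PBW type for quantum affine algebras, Comm. Math. Phys. 165 (1994), 193--199.
\bibitem[BN]{BN} J. Beck, H. Nakajima, Crystal bases and two-sided cells of quantum affine algebras, Duke Math. J. 123 (2004), 335--402.
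\bibitem[CP1]{CP1} V. Chari, A. Pressley, Quantum affine algebras, Comm. Math. Phys. 142 (1991), 261--283.
\bibitem[CP2]{CP2} V. Chari, A. Pressley, Twisted quantum affine algebras, Comm. Math. Phys. 196 (1998), 461--476.
\bibitem[CP3]{CP3} V. Chari, A. Pressley, Weyl modules for classical and quantum affine algebras, Represent. Theory 5 (2001), 191--223.
\bibitem[CP4]{CP4} V. Chari, A. Pressley, Quantum affine algebras and their representations, CMS Conf. Proc. 16 (1995), 59--78.
\bibitem[Da]{Da} I. Damiani, The $R$-matrix for (twisted) affine quantum algebras, in: Representations and quantizations (Shanghai, 1998), China Higher Education Press, 2000, 89--144.
\bibitem[DE]{DE} J. Ding, P. Etingof, The center of a quantum affine algebra at the critical level, Math. Res. Lett. 1 (1994), 469--480.
\bibitem[D1]{D1} V. Drinfeld, A new realization of Yangians and quantized affine algebras, Soviet Math. Dokl. 36 (1988), 212--216.
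\bibitem[D2]{D2} V. Drinfeld, On almost cocommutative Hopf algebras, Leningrad Math. J. 1 (1990), 321--342.
\bibitem[EKP]{EKP} B. Enriquez, S. Khoroshkin, S. Pakuliak, Weight functions and Drinfeld currents, Comm. Math. Phys. 276 (2007), 691--725.
\bibitem[FF]{FF} B. Feigin, E. Frenkel, Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras, Internat. J. Modern Phys. A 7, Suppl. 1A (1992), 197--215.
\bibitem[FJMR]{FJMR} L. Frappat, N. Jing, A. Molev, E. Ragoucy, Higher Sugawara operators for the quantum affine algebras of type $A$, Comm. Math. Phys. 345 (2016), 631--657.
\bibitem[F]{F} E. Frenkel, Langlands correspondence for loop groups, Cambridge University Press, 2007.
\bibitem[FR1]{FR1} E. Frenkel, N. Reshetikhin, Quantum affine algebras and deformations of the Virasoro and $W$-algebras, Comm. Math. Phys. 178 (1996), 237--264.
\bibitem[FR2]{FR2} E. Frenkel, N. Reshetikhin, The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras, Contemp. Math. 248 (1999), 163--205.
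\bibitem[H]{H} D. Hernandez, Kirillov--Reshetikhin conjecture: the general case, Int. Math. Res. Not. (2010), 149--193.
\bibitem[JKMY]{JKMY} N. Jing, S. Ko\v zi\'c, A. Molev, F. Yang, Center of the quantum affine vertex algebra in type $A$, J. Algebra 496 (2018), 138--186.
\bibitem[JLM]{JLM} N. Jing, M. Liu, A. Molev, Quantum Sugawara operators in type $A$, Adv. Math. 456 (2024).
\bibitem[KS]{KS} S. Khoroshkin, A. Shapiro, Weight function for the quantum affine algebra $U_q(A_2^{(2)})$, arXiv:1009.1933.
\bibitem[L]{L} G. Lusztig, Introduction to quantum groups, Birkh\"auser, 1993.
\bibitem[RS]{RS} N. Reshetikhin, M. Semenov-Tian-Shansky, Central extensions of quantum current groups, Lett. Math. Phys. 19 (1990), 133--142.
\bibitem[R]{R} M. Rosso, Analogues de la forme de Killing et du th\'eor\`eme d'Harish-Chandra pour les groupes quantiques, Ann. Sci. \'Ecole Norm. Sup. 23 (1990), 445--467.
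\end{thebibliography}

\end{document}
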